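\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\Vbar}{\overline{V}}
\newcommand{\cris}{\mathrm{cris}}
\newcommand{\dR}{\mathrm{dR}}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ind}{ind}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}{Conjecture}
\newtheorem*{thmM}{Theorem M}
\newtheorem*{thmMp}{Theorem M$'$}
\newtheorem*{corC}{Corollary C}

\title[Reductions of large slope]{Reductions of crystalline representations
of large slope via the Gauss valuation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
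Let $p$ be a prime and let $V_{k,a}$ be the irreducible two-dimensional
crystalline representation of weight $k\geq 2$ and Frobenius trace $a$.
Arsovski showed, by means of the local Langlands correspondence, that
$V_{k,a}$ and $V_{k,0}$ have the same semi-simple reduction if $p>3$,
$p+1\nmid k-1$, and
$v_p(a)>\lfloor\frac{k-1}{p+1}\rfloor+\lfloor\log_p(k-1)\rfloor$.
We give a short proof that consists of a successive approximation in a ring of
crystalline periods. It works for all $p$ and $k$ under the weaker hypothesis
$v_p(a)>\lfloor\frac{k}{p+1}\rfloor$. For odd $p$, one more step gives the
predicted bound $\lfloor\frac{k-1}{p+1}\rfloor$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
Fix a prime $p$ and a level $N$ prime to $p$. The supersingularity of an
eigenform of weight $k\geq2$ and level $\Gamma_0(Np)$ is the valuation of its
$U_p$-eigenvalue divided by $k-1$. Write $\mu_k$ for the probability measure on
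$[0,1]$ that records the supersingularities of the $p$-old eigenforms of weight
$k$. The computations in~\cite{Gou01} suggested the following.

\begin{conjecture}[Gouv\^ea]
As $k$ tends to infinity through even values, $\mu_k$ tends to the uniform
measure on $[0,\frac1{p+1}]\cup[\frac p{p+1},1]$.
\end{conjecture}

The gap in the middle of this set should be visible in every single weight if
$p$ is $\Gamma_0(N)$-regular in the sense of Buzzard~\cite{Buz05}. For $p>3$,
regularity amounts to the condition that the modulo $p$ Galois representation
of every cuspidal eigenform of level $\Gamma_0(N)$ is reducible at $p$. One is
thus led to a local question: how large can the slope of a crystalline
representation be before its reduction stops changing?

\subsection{Galois representations}
For $k\geq 2$ and $a\in\overline{\QQ}_p$ with $v_p(a)>0$, let $V_{k,a}$ be the
irreducible crystalline representation of $G=\Gal(\overline{\QQ}_p/\QQ_p)$ with
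Hodge--Tate weights $0,k-1$ and Frobenius polynomial $X^2-aX+p^{k-1}$. Let
$\Vbar_{k,a}$ be its semi-simplified reduction. The first two results below
were obtained with Wach modules~\cite{BLZ04} and with Kisin
modules~\cite{BL22}, respectively.

\begin{theorem}[Berger--Li--Zhu]\label{thmBLZ}
One has $\Vbar_{k,a}\cong\Vbar_{k,0}$ for
$v_p(a)>\lfloor\frac{k-2}{p-1}\rfloor$.
\end{theorem}

\begin{theorem}[Bergdall--Levin]\label{thmBL}
One has $\Vbar_{k,a}\cong\Vbar_{k,0}$ for $v_p(a)>\lfloor\frac{k-1}{p}\rfloor$.
\end{theorem}

The predicted bound is $\lfloor\frac{k-1}{p+1}\rfloor$; see subsection~1.1
of~\cite{BL22}. The main theorem of~\cite{Ars} comes within a logarithm of it.

\begin{theorem}[Arsovski]\label{thmArs}
Suppose that $p>3$ and $p+1\nmid k-1$. One has $\Vbar_{k,a}\cong\Vbar_{k,0}$ for
$v_p(a)>\lfloor\frac{k-1}{p+1}\rfloor+\lfloor\log_p(k-1)\rfloor$.
\end{theorem}

Arsovski's proof combines theorem~\ref{thmBLZ}, the $p$-adic and modulo $p$
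local Langlands correspondences, families of trianguline representations, and a
series of estimates for binomial coefficients. Later,
Liu--Truong--Xiao--Zhao~\cite{LTXZ} deduced from their local ghost theorem that
$v_p(a)\leq\lfloor\frac{k-1}{p+1}\rfloor$ if $p\geq11$ and $\Vbar_{k,a}$ is
reducible and very generic, and Wang~\cite{Wan} extended the local ghost theorem
to the tr\`es ramifi\'ee case. These results concern reducible reductions only,
so they do not recover theorem~\ref{thmArs}.

\subsection{Main results of this article}

\begin{thmM}
For every prime $p$ and every $k\geq2$, if
$v_p(a)>\lfloor\frac{k}{p+1}\rfloor$ then $\Vbar_{k,a}\cong\Vbar_{k,0}$.
\end{thmM}

This contains theorem~\ref{thmArs}. Indeed, $\lfloor\frac{k}{p+1}\rfloor$ and
$\lfloor\frac{k-1}{p+1}\rfloor$ are equal unless $p+1\mid k$, and in that case
they differ by $1\leq\lfloor\log_p(k-1)\rfloor$. For odd $p$, a supplementary
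argument removes this difference too.

\begin{thmMp}
For every odd prime $p$ and every $k\geq2$, if
$v_p(a)>\lfloor\frac{k-1}{p+1}\rfloor$ then $\Vbar_{k,a}\cong\Vbar_{k,0}$.
\end{thmMp}

As a consequence, the limit statement in corollary~C of~\cite{Ars} can be made
exact.

\begin{corC}
For a $\Gamma_0(N)$-regular prime $p>3$, every $\mu_k$ is supported on
$[0,\frac1{p+1}]\cup[\frac p{p+1},1]$.
\end{corC}

To prove theorem~M, we view $V_{k,a}$ as the space of solutions of
$(\varphi^2+p^{k-1})x=a\varphi x$ in $\Fil^{k-1}B_{\max}^+$, and we deform a
solution for $a=0$ into a power series in $a$. Since $G$ preserves the Gauss
valuation $v$ of $B^+_{\max}$, a congruence between solutions is at once an
isomorphism between reductions. Each term of the series is obtained from an
equation that controls $v(y)$ and $v(\varphi^2y)$ for an unknown $y$, while the
next term depends on $\varphi y$. The constant $\frac1{p+1}$ comes from the
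three circles inequality
\[
v(\varphi y)\geq\tfrac{p}{p+1}\,v(y)+\tfrac1{p+1}\,v(\varphi^2y),
\]
which we use in a discrete form (lemma~\ref{lemCircles}).

The idea of deforming from $a=0$ goes back to~\cite{BLZ04}. The closest earlier
argument is that of Bergdall--Levin~\cite{BL22}: their disc $|u|\leq p^{-1/p}$
corresponds to our ring, and their factor $(1+u^p/p)^{k-1}$ is our $Q^{k-1}$.
They go on to construct an integral Kisin module, a step that we do not need.
The method of lemmas~\ref{lemMonomial} and~\ref{lemSolve}, solving a polynomial
equation in characteristic $p$ and then correcting the error, is the classical
one of Fontaine--Laffaille~\cite{FL82} and Fontaine~\cite{Fon94}. The three
circles inequality is the well-known concavity of Gauss valuations~\cite{FF18}.

\subsection{Organization}
Section~\ref{secDef} (``\textsc{Definitions}'') lists the standard facts about
period rings that we use and describes $V_{k,a}$ in terms of them.
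Section~\ref{secGen} (``\textsc{General results about} $B^+_{\max}$'') contains
three short lemmas. In section~\ref{secPro} (``\textsc{Proofs}'') we deduce
theorem~M, and afterwards theorem~M$'$ and corollary~C.
Theorems~\ref{thmBLZ}--\ref{thmArs} are not used.

\section{Definitions}\label{secDef}

\subsection{Notation}
Put $h=k-1$. Let $E$ be a finite extension of $\QQ_p$ that contains $a$, with
ring of integers $\OO$ and maximal ideal $\mm$. Tensor products are over
$\ZZ_p$, and all operators are extended $E$-linearly.

Let $R=\varprojlim_{x\mapsto x^p}\OO_{\CC_p}$, with the valuation
$v(b)=v_p(b^{(0)})$. It is the ring of integers of an algebraically closed field
of characteristic $p$. Let $A=W(R)$, with its Frobenius $\varphi$ and its action
of $G$. We call an element $p^n[b]$, with $n\in\ZZ$ and $b\in R$, a
\emph{monomial}. Each element of $A[1/p]$ is uniquely a sum
$\sum_{n\gg-\infty}p^n[b_n]$, and
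\begin{equation}\label{eqGauss}
\textstyle v\big(\sum_n p^n[b_n]\big)=\min_n\,(n+v(b_n))
\end{equation}
defines a multiplicative valuation on $A[1/p]$, the Gauss valuation (section~1.4
of~\cite{FF18}). Let $B$ be the completion, and for real $t$ let
\[
B_t=\{x\in B : v(x)\geq t\}.
\]
Formula~\eqref{eqGauss} shows that $G$ preserves $v$ and that
$v(\varphi x)\geq v(x)$. So $\varphi$ and the action of $G$ extend to $B$ with
the same properties.

\subsection{Crystalline periods}
The ring $B$ is the one usually denoted by $B^+_{\max}$. We need two standard
facts.
\begin{itemize}
\item[(i)] There are inclusions $\varphi(B)\subset B^+_{\cris}\subset B\subset
B^+_{\dR}$, compatible with $G$ and, for the first three rings, with $\varphi$
(section~III.2 of~\cite{Col98}; see also section~1.10 of~\cite{FF18}). We give
$B$ and $B_{\cris}$ the filtrations induced from $B_{\dR}$.
\item[(ii)] If $x\in B_{\cris}$ and $\varphi^nx\in\Fil^0B_{\cris}$ for all
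$n\geq0$, then $\varphi^2x\in B^+_{\cris}$ (th\'eor\`eme~5.3.7(i)
of~\cite{Fon94}).
\end{itemize}
By definition (\cite{CF00} and section~3.1 of~\cite{Bre03}), $V_{k,a}$ is the
two-dimensional crystalline representation over $E$ such that
$D_{\cris}(V_{k,a}^*)=Ee_1\oplus Ee_2$, where
\[
\varphi e_1=p^he_2,\qquad \varphi e_2=-e_1+ae_2,
\]
the filtration jumps at $0$ and $h$, and $\Fil^h=Ee_1$. Thus $V_{k,a}$ is the
space of $E$-linear maps $Ee_1\oplus Ee_2\to E\otimes B_{\cris}$ that respect
$\varphi$ and the filtration. Evaluation at $e_1$ identifies it with the space
of those $x\in E\otimes\Fil^hB_{\cris}$ that satisfy
$\varphi x\in E\otimes\Fil^0B_{\cris}$ and $(\varphi^2+p^h)x=a\varphi x$.

By this equation, all $\varphi^nx$ then lie in $\Fil^0$, and
$x=p^{-2h}(a-\varphi)^2\varphi^2x$. So $x\in E\otimes B^+_{\cris}$ by~(ii).
Conversely, the same formula and~(i) show that a solution in $E\otimes B$ lies
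in $E\otimes B^+_{\cris}$. Therefore, as representations of $G$,
\begin{equation}\label{eqV}
V_{k,a}=\{x\in E\otimes\Fil^hB : (\varphi^2+p^h)x=a\varphi x\}.
\end{equation}
The same description holds for $V_{k,0}$, which we also take over $E$.

\subsection{More notation}
Choose $\varpi\in R$ with $(\varpi^{(0)})^p=-p$, so that $v(\varpi)=\frac1p$.
Put
\[
\eta=[\varpi]+p,\qquad Q=\frac{\varphi(\eta)}p=1+\frac{[\varpi^p]}p,\qquad
P=\varphi(Q)=1+\frac{[\varpi^{p^2}]}p.
\]
The element $pQ$ is the usual generator of the kernel of
$\theta:A\to\OO_{\CC_p}$. In particular $Q^hB\subset\Fil^hB$. As $v(Q)=0$,
multiplication by $Q$ is an isometry, so $Q^hB$ is closed in $B$. For $y\in B$
we define
\[
Ly=P^h\varphi^2y+\eta^hy,\qquad
w(y)=\min\{v(\varphi^2y),\ v(y)+\tfrac hp\}.
\]
So $w(y)$ is the smaller of the valuations of the two terms of $Ly$. The
operator $L$ is chosen so that
\begin{equation}\label{eqL}
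(\varphi^2+p^h)(Q^h\varphi y)=\varphi(Ly).
\end{equation}

The function $w$ satisfies the ultrametric inequality, and
$v\leq w\leq v+\frac hp$. The finite sums $\sum_np^n[b_n]$ are dense in $B$, and
on such a sum both $v$ and $w$ are the minimum of their values on the monomials.
This gives the following principle.
\begin{itemize}
\item[(D)] Every $y\in B$ is a limit of finite sums of monomials, where each of
the monomials has $v\geq v(y)$ and $w\geq w(y)$.
\end{itemize}

\section{General results about $B^+_{\max}$}\label{secGen}

\begin{lemma}\label{lemMonomial}
For every monomial $g=p^n[b]$ there is a monomial $y=p^n[\beta]$, with the same
$n$, such that $w(y)\geq v(g)$ and $v(Ly-g)\geq v(g)+\frac12$.
\end{lemma}

\begin{proof}
We may assume that $b\ne0$. The polynomial $X^{p^2}+\varpi^hX-b$ splits over $R$
and the product of its roots is $\pm b$. So it has a root $\beta$ with
$p^2v(\beta)\geq v(b)$. Write $\beta^{p^2}=\lambda b$ with $\lambda\in R$. Then
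$\varpi^h\beta=(1-\lambda)b$, so $y=p^n[\beta]$ satisfies
\[
\varphi^2y=[\lambda]g,\qquad [\varpi^h]y=[1-\lambda]g.
\]
Hence $w(y)\geq v(g)$, and
\[
Ly-g=(P^h-1)\varphi^2y+(\eta^h-[\varpi^h])y+([\lambda]+[1-\lambda]-1)g.
\]
The three expressions in parentheses have valuations at least $p-1$,
$\frac hp+1-\frac1p$, and $1$, respectively; the last one lies in $pA$. So each
of the three terms has valuation at least $v(g)+\frac12$.
\end{proof}

\begin{lemma}\label{lemSolve}
For every $g\in B$ there is a $y\in B$ such that $Ly=g$ and $w(y)\geq v(g)$.
\end{lemma}

\begin{proof}
By~(D) and lemma~\ref{lemMonomial}, there is a $y_0$ with $w(y_0)\geq v(g)$ and
$v(g-Ly_0)\geq v(g)+\frac12$. Repeating this with $g-Ly_0$, and so on, we get
elements $y_i$ with $w(y_i)\geq v(g)+\frac i2$ and
$v(g-L(y_0+\dots+y_i))\geq v(g)+\frac{i+1}2$. Take $y=\sum_i y_i$.
\end{proof}

From now on $m\geq0$ is an integer, and we put
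\[
c=\frac m{p-1},\qquad e=h-(p+1)m,\qquad\text{so that}\qquad
m+c=pc,\qquad p^2c-h=c-e.
\]

\begin{lemma}\label{lemCircles}
If a monomial $y=p^n[\beta]$ satisfies $w(y)\geq pc+\delta$ with $\delta\geq0$,
then
\begin{equation}\label{eqCircles}
v(\varphi y)\geq c+\max\{(1-\tfrac1p)n,\ p\delta-e-(p-1)n\}.
\end{equation}
If $e\leq p-1$, then every $y\in B$ with $w(y)\geq pc$ satisfies
$v(\varphi y)\geq c$.
\end{lemma}

\begin{proof}
Since $v(\varphi^iy)=n+p^iv(\beta)$, we have
\[
v(\varphi y)=\tfrac1p\,v(\varphi^2y)+(1-\tfrac1p)n=p\,v(y)-(p-1)n.
\]
Substituting $v(\varphi^2y)\geq pc$ and $v(y)\geq pc+\delta-\frac hp$
gives~\eqref{eqCircles}. The first entry of the maximum is nonnegative for
$n\geq0$. If $e\leq p-1$, the second is nonnegative for $n\leq-1$. This proves
the last assertion for monomials, and (D) extends it to $B$.
\end{proof}

\section{Proofs}\label{secPro}

By a \emph{good lattice} for $m$ we mean an open, bounded, $G$-stable
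$\ZZ_p$-submodule $\Lambda\subset B$ with the following property:
\begin{equation}\label{eqGood}
\text{for each $g\in\Lambda$ there is a $y\in B$ with $Ly=p^mg$ and
$Q^h\varphi y\in\Lambda$.}
\end{equation}
The first two subsections prove theorem~M. The third is needed only for
theorem~M$'$ and corollary~C.

\subsection{If there is a good lattice for $m$ and $v_p(a)>m$, then
$\Vbar_{k,a}\cong\Vbar_{k,0}$}\label{subDeform}

Let $\Lambda$ be a good lattice. Then $\Lambda_\OO=\OO\otimes\Lambda$ is open,
closed, and bounded in the Banach space $E\otimes B$. By linearity,
\eqref{eqGood} holds for $\Lambda_\OO$ with $y\in E\otimes B$.
Using~\eqref{eqV}, we define $G$-stable lattices in $V_{k,a}$ and $V_{k,0}$ by
\[
T_a=V_{k,a}\cap\Lambda_\OO,\qquad T_0=V_{k,0}\cap\Lambda_\OO.
\]
We have $T_a\cap\mm\Lambda_\OO=\mm T_a$, and likewise for $T_0$. So $T_a/\mm T_a$
and $T_0/\mm T_0$ are two-dimensional subrepresentations of
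$\Lambda_\OO/\mm\Lambda_\OO$. It is enough to show that the first contains the
second.

Let $x_0\in T_0$. By~\eqref{eqGood} we can choose successively, for $n\geq1$,
elements $x_n=Q^h\varphi y_n\in\Lambda_\OO$ with $Ly_n=p^mx_{n-1}$.
By~\eqref{eqV} and~\eqref{eqL},
\[
(\varphi^2+p^h)x_0=0,\qquad(\varphi^2+p^h)x_n=p^m\varphi x_{n-1}\quad(n\geq1).
\]
Since $a/p^m\in\mm$, the series
\[
x=\sum_{n\geq0}(a/p^m)^nx_n
\]
converges in $\Lambda_\OO$. Its sum is congruent to $x_0$ modulo
$\mm\Lambda_\OO$ and satisfies $(\varphi^2+p^h)x=a\varphi x$. As $Q^hB$ is
closed, $x-x_0\in E\otimes Q^hB$, and therefore $x\in E\otimes\Fil^hB$. Hence
$x\in T_a$ by~\eqref{eqV}, as required.

\subsection{If $e\leq p-1$, then $B_c$ is a good lattice for $m$}\label{subBall}

The ball $B_c$ is open, bounded, and $G$-stable. For $g\in B_c$,
lemma~\ref{lemSolve} gives a $y$ with $Ly=p^mg$ and $w(y)\geq m+c=pc$. By
lemma~\ref{lemCircles}, $v(Q^h\varphi y)=v(\varphi y)\geq c$.

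\begin{proof}[Proof of theorem~M]
Take $m=\lfloor\frac k{p+1}\rfloor$. Then $e=k-1-(p+1)m\leq p-1$, so
subsections~\ref{subBall} and~\ref{subDeform} apply.
\end{proof}

\subsection{If $e=p$ and $p$ is odd, then there is a good lattice for
$m$}\label{subLast}

Choose $\gamma\in R$ of valuation $c$ and put
\[
M=[\gamma]A+B_{c+1/2},\qquad\Lambda=Q^hM+B_{c+1/2}.
\]
The ideals $[\gamma]A$ and $pQA=\ker\theta$ of $A$ are $G$-stable, so $\Lambda$
is $G$-stable. It is also open and bounded.

A monomial $y=p^n[\beta]$ with $w(y)\geq pc$ and $n\neq-1$ has $\varphi y\in M$.
Indeed, for $n=0$, \eqref{eqCircles} shows that $\gamma$ divides $\beta^p$. For
$n\geq1$ the maximum in~\eqref{eqCircles} is at least $1-\frac1p\geq\frac12$,
and for $n\leq-2$ it is at least $p-2\geq\frac12$. The same conclusion holds for
$n=-1$ if $w(y)\geq pc+\frac12$, because the maximum is then at least
$\frac p2-1\geq\frac12$. Since $M$ is closed, (D) gives
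\begin{equation}\label{eqM}
\varphi y\in M\quad\text{for all $y\in B$ with $w(y)\geq pc+\tfrac12$.}
\end{equation}

Now let $g\in\Lambda$. Every element of $A$ is a Teichm\"uller representative
modulo $p$, so $g\equiv Q^h[b]\bmod B_{c+1/2}$ for some $b\in R$ with
$v(b)\geq c$. Expand
\[
p^mQ^h[b]=\sum_{j=0}^h\binom hjg_j,\qquad g_j=p^{m-j}[\varpi^{pj}b]\in B_{pc}.
\]
The exponent $n=-1$ occurs only for $j=m+1$. That term lies in $B_{pc+1}$,
because $h-m=p(m+1)$ and therefore
\[
\binom h{m+1}=\frac{h-m}{m+1}\binom hm=p\binom hm.
\]
For $j\neq m+1$ let $y_j$ be the monomial that lemma~\ref{lemMonomial} attaches
to $g_j$, and let $y'=\sum_{j\neq m+1}\binom hjy_j$. Then $\varphi y'\in M$ and
$v(p^mg-Ly')\geq pc+\frac12$. By lemma~\ref{lemSolve} and~\eqref{eqM} there is a
$y''$ with $Ly''=p^mg-Ly'$ and $\varphi y''\in M$. So $y=y'+y''$
satisfies~\eqref{eqGood}.

\begin{proof}[Proof of theorem~M$'$]
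Take $m=\lfloor\frac{k-1}{p+1}\rfloor$, so that $e\leq p$. There is a good
lattice for $m$ by subsection~\ref{subBall} or~\ref{subLast}, and
subsection~\ref{subDeform} applies.
\end{proof}

\begin{proof}[Proof of corollary~C]
Let $f\in S_k(\Gamma_0(N))$ be an eigenform with $T_p$-eigenvalue $a$. Then $k$
is even, so $p+1\nmid k-1$, and $\Vbar_{k,0}\cong\ind(\omega_2^{k-1})$ is
irreducible (proposition~4.1.4 of~\cite{BLZ04}). If $v_p(a)>0$, the Galois
representation of $f$ restricts to $V_{k,a}$ on $G$ (see~\cite{Sch90}
and~\cite{Bre03}). Regularity and theorem~M$'$ therefore force
$v_p(a)\leq\frac{k-1}{p+1}$. The $U_p$-eigenvalues of the two oldforms attached
to $f$ are the roots of $X^2-aX+p^{k-1}$, and their valuations are then $v_p(a)$
and $k-1-v_p(a)$.
\end{proof}

\end{document}
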